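\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\delta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cc}{\mathsf c}
\newcommand{\hh}{\mathsf h}
\newcommand{\Sk}{\mathsf{Sk}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\ud}{\,\mathrm d}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\allowdisplaybreaks

\begin{document}

\title{A characterization of sketchable metrics, with sharp distortion bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Andoni, Krauthgamer and Razenshteyn proved that the sketchable norms are those that embed into $\ell_{1-\e}$ with bounded distortion. Khot and Naor showed that for $\e<\frac12$ a sketchable $n$-point metric space may require distortion $(\log\log n)^{\frac{1-2\e}{2(1-\e)}}$. We prove that the worst distortion in this range has order exactly $(\log n)^{\frac{1-2\e}{2(1-\e)}}$. For $\e>\frac12$ we prove that every sketchable metric space embeds into $\ell_{1-\e}$ with bounded distortion, which characterizes sketchability for all finite metric spaces. At $\e=\frac12$ the worst distortion is $(\log\log n)^{1-o(1)}$. This answers the questions of Khot and Naor on the embeddability of sketchable metrics.
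\end{abstract}

\section{Introduction}

We begin with the definition of sketchability, which goes back to Saks and Sun~\cite{SS02}, in the form used in~\cite{KN18}. Let $s\in\mathbb N$ and $D\ge1$. A metric space $(M,d)$ is $(s,D)$-sketchable if for each $r>0$ one can find a decoder $\mathsf R:\{0,1\}^s\times\{0,1\}^s\to\{0,1\}$ and a random labeling $\Sk:M\to\{0,1\}^s$ such that for all $x,y\in M$,
\begin{equation}\label{eq:sketch}
\P\big[\mathsf R(\Sk(x),\Sk(y))=0\big]\ \begin{cases}\ge\frac35&\text{if } d(x,y)\le r,\\[2pt] \le\frac25&\text{if } d(x,y)>Dr.\end{cases}
\end{equation}
A family of spaces is sketchable if this holds with $s,D=O(1)$. Hilbert space is sketchable~\cite{IM98,KOR00}. Hence so is any metric that is within a constant factor of a squared Hilbertian distance.

\subsection{Sketchability versus embeddability}
For a finite metric space $(M,d)$ and $\e\in[0,1)$, let $\alpha_\e(M)$ be the infimum of those $\alpha\ge1$ for which some $f:M\to\ell_{1-\e}$ satisfies
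$$
\forall\,x,y\in M,\qquad d(x,y)\le\|f(x)-f(y)\|_{1-\e}\le\alpha d(x,y).
$$
By Indyk's algorithm~\cite{Ind06}, $M$ is $(O_\e(1),O(\alpha_\e(M)))$-sketchable. Andoni, Krauthgamer and Razenshteyn~\cite{AKR18} proved the converse for norms, for every $\e\in(0,1)$, and asked about general metrics. To discuss their question, put
$$
\alpha_\e^{s,D}(n)=\sup\big\{\alpha_\e(M):\ M\text{ is }(s,D)\text{-sketchable and }|M|\le n\big\}.
$$
Khot and Naor~\cite[Theorem~2]{KN18} proved that for suitable constants $s,D$ and all $\e\in(0,\frac12)$, this quantity is at least a constant multiple of $(\log\log n)^{(1-2\e)/(2(1-\e))}$. They also announced an improvement to $\exp(c(1-2\e)\sqrt{\log\log n})$, based on~\cite{KM13}. They asked whether a power of $\log n$ is attainable, and whether $\alpha_0^{s,D}(n)\le(\log n)^{1/2+o(1)}$ \cite[Question~4]{KN18}. Both answers are positive, and the order of growth can be found exactly.

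\medskip
\noindent{\em Asymptotic notation.} We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Subscripts indicate parameters on which $C$ may depend. The letters $c,C$ denote positive universal constants that may change from line to line. Throughout, $n\ge16$.

\begin{theorem}[sharp distortion for $\e<\frac12$]\label{thm:sharp}
There are universal constants $s_0,D_0$ such that for all $s\ge s_0$, $D\ge D_0$ and $\e\in[0,\frac12)$,
$$
(\log n)^{\frac{1-2\e}{2(1-\e)}}\lesssim\alpha_\e^{s,D}(n)\lesssim_{s,D,\e}(\log n)^{\frac{1-2\e}{2(1-\e)}}.
$$
\end{theorem}

Question~3 of~\cite{KN18} asks whether bounded distortion is guaranteed for some $\e\in[\frac12,1)$, possibly for $\e=\frac12$. Its authors considered counterexamples to be more likely. The next two theorems show that every $\e>\frac12$ works and that $\e=\frac12$ does not.

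\begin{theorem}[characterization of sketchable metrics]\label{thm:char}
If $\e\in(\frac12,1)$, then every finite $(s,D)$-sketchable metric space $M$ satisfies $\alpha_\e(M)\lesssim_\e sD$. Thus a family of finite metric spaces is sketchable if and only if $\alpha_\e$ is bounded on it for some, or equivalently every, $\e\in(\frac12,1)$.
\end{theorem}

\begin{theorem}[the critical exponent]\label{thm:crit}
For $s\ge s_0$, $D\ge D_0$ and all large $n$,
$$
\frac{\log\log n}{(\log\log\log n)^5}\lesssim\alpha_{1/2}^{s,D}(n)\lesssim sD\log\log n.
$$
\end{theorem}

\begin{question}
Theorem~\ref{thm:crit} is sharp only up to a power of $\log\log\log n$, and we have not been able to close this gap. Is $\alpha_{1/2}^{s,D}(n)\asymp_{s,D}\log\log n$?
\end{question}

\subsection{Metric embeddings}
Let $\cc_p(M,d)$ be the least bi-Lipschitz distortion of $(M,d)$ in $L_p$. Recall that $\cc_1\le\cc_2$.

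\subsubsection{Snowflakes}
The following fact translates the above theorems into statements about the snowflakes $(M,d^\theta)$.

\begin{fact}[{\cite[Fact~6]{KN18}}]\label{fact}
If $M$ is finite and $\theta=1-\e$, then $\alpha_\e(M)=\cc_1(M,d^\theta)^{1/\theta}$.
\end{fact}

Theorems~\ref{thm:sharp}, \ref{thm:char} and~\ref{thm:crit} are immediate from Fact~\ref{fact} and the next three results.

\begin{theorem}[Euclidean embeddings of sketchable metrics]\label{thm:upper}
If $(M,d)$ is $(s,D)$-sketchable and $|M|\le n$, then $\cc_2(M,d)\lesssim_{s,D}\sqrt{\log n}$ and
$$
\cc_2(M,d^\theta)\lesssim_\theta\begin{cases}(sD)^\theta&\text{if }0<\theta<\frac12,\\ \sqrt{sD\log\log n}&\text{if }\theta=\frac12,\\ \sqrt s\,D^\theta(\log n)^{\theta-\frac12}&\text{if }\frac12<\theta<1.\end{cases}
$$
\end{theorem}

\begin{theorem}[non-embeddability on average]\label{thm:tower}
For every $n$ there is a metric space $(M,\rho)$ with $|M|\le n$ and $\cc_2(M,\sqrt\rho)\lesssim1$, and a probability measure $\mu$ on $M$ that is not a point mass, with the following property. If $\theta\in[\frac12,1]$ and $f:M\to L_1$ is $1$-Lipschitz with respect to $\rho^\theta$, then
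$$
\iint\|f(p)-f(p')\|_1\ud\mu(p)\ud\mu(p')\lesssim(\log n)^{\frac12-\theta}\iint\rho(p,p')^\theta\ud\mu(p)\ud\mu(p').
$$
\end{theorem}

\begin{theorem}[non-embeddability of the $\frac12$-snowflake]\label{thm:end}
For all large $n$ there is an $(O(1),O(1))$-sketchable metric space $(M,\rho)$ with $|M|\le n$ and $\cc_1(M,\sqrt\rho)^2\gtrsim\log\log n/(\log\log\log n)^5$.
\end{theorem}

\subsubsection{Earlier work and the sources of the arguments}
For $\theta=1$, Naor and Young~\cite{NY18} proved a $\sqrt{\log n}$ lower bound for metrics of negative type. Chang, Naor and Ren~\cite{CNR24}, refining~\cite{ARV09}, proved the matching upper bound for all spaces that embed quasisymmetrically into Hilbert space. The examples of~\cite{NY18} are doubling, so their snowflakes embed with bounded distortion~\cite{Ass83}. The examples of~\cite{KN18} are the hypercube quotients of~\cite{DKSV06}.

The work closest to Theorem~\ref{thm:tower} is a recent preprint of OpenAI~\cite{OAI26}, which constructs metrics of negative type whose average distortion in $L_1$ is $\gtrsim\sqrt{\log n}/(\log\log n)^3$. Their shortest relevant distances are smaller than their diameter by a very large power of $\log n$, so a direct application to snowflakes is informative only for very small $\e$. We take from~\cite{OAI26} the idea of rounding one Euclidean space in several ways, so that a smoothed cut cannot have a sparse gradient in all of them. Here the rounding varies gradually over a base space, and the construction is iterated. The variation is slow in Hellinger distance but not in total variation, a discrepancy that also underlies~\cite{Raz11}. Our spaces are half-snowflakes in the sense of Lee and Moharrami~\cite{LM10}. We do not claim that they are of negative type, so Theorem~\ref{thm:tower} does not improve the Goemans--Linial integrality gap.

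Theorem~\ref{thm:upper} is proved by smoothing the sketch along a Markov chain. As in~\cite{AKR18}, we obtain single-scale maps by duality. Smoothing of this kind appears in Ball's work on Markov cotype~\cite{Bal92}. Entropy increments were used to control gradients in~\cite{EK10,BDKY15}. The forward--backward martingale argument is that of~\cite{NPSS06}, and the gluing of scales is Assouad's~\cite{Ass83}.

\section{Proof of Theorem~\ref{thm:upper}}

Put $m=\log n$ and $\omega(u)=\min\{u,mu^2\}$.

\begin{lemma}\label{lem:scale}
Let $(M,d)$ be $(s,D)$-sketchable with $|M|\le n$. For every $r>0$ there is a map $F_r$ from $M$ to the unit ball of a Hilbert space such that for all $x,y\in M$,
$$
\|F_r(x)-F_r(y)\|^2\lesssim s\,\omega\big(d(x,y)/r\big),\qquad\text{and}\qquad d(x,y)>(D+1)r\implies\|F_r(x)-F_r(y)\|\gtrsim1.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper} assuming Lemma~\ref{lem:scale}]
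Let $\theta\in(0,1)$, fix $x_0\in M$, and set $f=\bigoplus_{r\in2^\Z}r^\theta(F_r-F_r(x_0))$. Write $d=d(x,y)$. A scale $r\in[\frac d{4D},\frac d{2D})$ gives $\|f(x)-f(y)\|\gtrsim(d/D)^\theta$. In the other direction,
$$
\|f(x)-f(y)\|^2\lesssim\sum_{r\in2^\Z}r^{2\theta}\min\Big\{1,\frac{sd}r,\frac{smd^2}{r^2}\Big\}.
$$
If $\theta<\frac12$, splitting the sum at $r=sd$ bounds it by $O_\theta((sd)^{2\theta})$. Otherwise, split it at $r=d$ and $r=md$. This gives $O(sd\log m)$ if $\theta=\frac12$, and $O_\theta(sm^{2\theta-1}d^{2\theta})$ if $\theta>\frac12$.

It remains to treat $\theta=1$. By~\cite{CNR24}, $\cc_2(M,d)\lesssim_\eta\sqrt{\log n}$ if there is an injection $f$ into Hilbert space such that $d(x,y)\le\eta d(x,z)$ implies $\|f(x)-f(y)\|\le\frac12\|f(x)-f(z)\|$. The embedding for $\theta=\frac14$ has this property with $\eta=\eta(s,D)>0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
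Normalize $r=1$. Call $(x,y)$ far if $d(x,y)>D+1$; we may assume that there is a far pair. The kernels $K(x,y)=\|F(x)-F(y)\|^2$ with $\|F\|\le1$ form a compact convex set. By the minimax theorem, it suffices to take symmetric probability measures $\nu$ on pairs of distinct points and $\mu$ on far pairs, and to find such a kernel with
\begin{equation}\label{eq:dual}
\int\frac K{\omega(d)}\ud\nu\lesssim s\qquad\text{and}\qquad\int K\ud\mu\gtrsim1.
\end{equation}
Let $\pi$ be the average of the marginal of $\mu$ and the uniform measure. Let $\tau\in(0,1)$ be a small universal constant. For a large integer $T$, define a reversible transition matrix $Q$ by
$$
\pi(x)Q(x,y)=\frac\tau T\cdot\frac{\nu(x,y)}{\omega(d(x,y))}\qquad(x\ne y).
$$
We choose $T$ so that $Q(x,x)\ge\frac12$ for all $x$. The stationary chain $(X_t)$ satisfies $\sum_{t=1}^T\E\,\omega(d(X_{t-1},X_t))=\tau$.

We first show that the chain stays near its starting point:
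\begin{equation}\label{eq:stay}
\forall\,t\le T,\qquad\E\,d(X_0,X_t)\lesssim\sqrt\tau.
\end{equation}
The map $\psi(x)=(d(x,z))_{z\in M}$ satisfies $d(x,y)\le\|\psi(x)-\psi(y)\|_m\le e\,d(x,y)$. The steps that are longer than $1/m$ have expected total length at most $\tau$. For the other steps, put $\Gamma(x,y)=(\psi(y)-\psi(x))\1_{\{d(x,y)\le1/m\}}$ and $b(x)=\sum_yQ(x,y)\Gamma(x,y)$. Then $\sum_{k=1}^T\E\|\Gamma(X_{k-1},X_k)\|_m^2\lesssim\tau/m$. Since $\Gamma$ is antisymmetric,
$$
2\sum_{k=1}^t\Gamma(X_{k-1},X_k)=\sum_{k=1}^t\big(\Gamma(X_{k-1},X_k)-b(X_{k-1})\big)-\sum_{k=1}^t\big(\Gamma(X_k,X_{k-1})-b(X_k)\big)+b(X_0)-b(X_t).
$$
The first sum on the right is a martingale, and the second is a martingale in reversed time. Martingale differences $Y_k$ in $\ell_m$ satisfy $\E\|\sum Y_k\|_m^2\lesssim m\sum\E\|Y_k\|_m^2$; see~\cite{NPSS06}. So the left side has second moment $O(\tau)$, which proves~\eqref{eq:stay}.

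For each realization of $\Sk$, let $p_t(x)$ be the law of $\Sk(X_t)$ given $X_0=x$. Put $F_t(x)=\sqrt{p_t(x)}$, a unit vector in the space of square integrable $\R^{\{0,1\}^s}$-valued functions of $\Sk$. Let $H_t\in[0,s]$ be the expected entropy of $p_t(X_0)$. Since $p_{t+1}(x)=\sum_yQ(x,y)p_t(y)$, and relative entropy dominates the squared distance between square roots,
$$
H_{t+1}-H_t=\E\,\mathrm{KL}\big(p_t(X_1)\,\big\|\,p_{t+1}(X_0)\big)\ge\E\|F_t(X_1)-F_{t+1}(X_0)\|^2.
$$
As $Q(x,x)\ge\frac12$, also $\E\|F_t(X_0)-F_{t+1}(X_0)\|^2\le2(H_{t+1}-H_t)$. Hence some $t<T$ satisfies $\E\|F_t(X_0)-F_t(X_1)\|^2\le6s/T$. For the kernel $K$ of $F_t$, this says that $\int K/\omega(d)\ud\nu\le6s/\tau$.

Finally, let $(x,y)$ be far, and put $q(x)=\P[d(X_t,x)>1\mid X_0=x]$. Apply the test $\mathsf R(\cdot,\Sk(x))=0$ to a sample from $p_t(x)$ and to a sample from $p_t(y)$. By~\eqref{eq:sketch}, the expected total variation distance between these two laws is at least $\frac15-q(x)-q(y)$. It is also at most $\sqrt{K(x,y)}$. By~\eqref{eq:stay}, $\int\sqrt K\ud\mu\ge\frac15-O(\sqrt\tau)$. For small $\tau$ this completes the proof of~\eqref{eq:dual}.
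\end{proof}

\section{Proof of Theorem~\ref{thm:tower}}

We write $\E_i$ for the average over a finite index set. Pseudometric spaces are identified with their metric quotients, whose points we call classes.

\subsection{Weighted fibers}
Let $(Y,d)$ be a finite pseudometric space, let $Z\subseteq\Z^N$ be finite, and let $a:Y\to[0,1]^N$ be a system of weights. For $\xi\in Y$ and $x,x'\in Z$, put
$$
\hh_\xi(x,x')=\E_i\big[a_i(\xi)^4\1_{\{x_i\ne x_i'\}}\big]\qquad\text{and}\qquad\Phi(\xi,x)=\frac1{\sqrt N}\big(a_i(\xi)^2e_{x_i}\big)_{i=1}^N\in\ell_2(\Z)^N.
$$
Join $(\xi,x)$ to $(\xi',x)$ by a vertical edge of length $d(\xi,\xi')$. Join $(\xi,x)$ to $(\xi,x')$ by a horizontal edge of length $\hh_\xi(x,x')$. Let $\mathsf d$ be the resulting path pseudometric on $Y\times Z$. For $p=(\xi,x)$ and $p'=(\xi',x')$ we clearly have
\begin{equation}\label{eq:trivial}
d(\xi,\xi')\le\mathsf d(p,p')\le d(\xi,\xi')+\hh_\xi(x,x').
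\end{equation}
A coordinate of weight zero can be changed at no cost. The next lemma shows that this creates no significant shortcuts.

\begin{lemma}\label{lem:fiber}
Suppose that for all $\xi,\xi'\in Y$,
\begin{equation}\label{eq:holder}
\E_i|a_i(\xi)-a_i(\xi')|^2\lesssim d(\xi,\xi')\qquad\text{and}\qquad\E_i|a_i(\xi)-a_i(\xi')|^4\lesssim d(\xi,\xi')^{11/10}.
\end{equation}
Then $\hh_\xi(x,x')\le\|\Phi(p)-\Phi(p')\|^2\le C_0\,\mathsf d(p,p')$, where $C_0\ge1$ is universal.
\end{lemma}

\begin{proof}
We first use the usual bisection argument to show that every chain $\xi_0,\ldots,\xi_k$ in $Y$ of length $r$ satisfies
\begin{equation}\label{eq:maximal}
\Big(\E_i\max_t|a_i(\xi_t)-a_i(\xi_0)|^4\Big)^{1/4}\le C_1r^{11/40}.
\end{equation}
Induct on $k$. Choose $j\ge1$ so that $\xi_0,\ldots,\xi_{j-1}$ and $\xi_j,\ldots,\xi_k$ both have length at most $r/2$. The maximum in~\eqref{eq:maximal} is at most $|a_i(\xi_j)-a_i(\xi_0)|$ plus the larger of the maxima for the two subchains. So the left side is at most $Cr^{11/40}+2^{1/4}C_1(r/2)^{11/40}$. Since $\frac{11}{40}>\frac14$, the induction closes if $C_1$ is large.

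Consider a path from $p$ to $p'$ of vertical length $r$ and horizontal length $h$. If $x_i\ne x_i'$, then coordinate $i$ changes along a horizontal edge above some $\xi_t$, and $a_i(\xi)^4\le8a_i(\xi_t)^4+8|a_i(\xi_t)-a_i(\xi)|^4$. By~\eqref{eq:maximal}, $\hh_\xi(x,x')\lesssim h+\min\{1,r^{11/10}\}\le h+r$. Thus $\hh_\xi(x,x')\lesssim\mathsf d(p,p')$, and by symmetry the same holds for $\hh_{\xi'}$. It remains to note that
$$
\hh_\xi(x,x')\le\|\Phi(p)-\Phi(p')\|^2\le4\E_i|a_i(\xi)-a_i(\xi')|^2+\hh_\xi(x,x')+\hh_{\xi'}(x,x').\qedhere
$$
\end{proof}

\subsection{A Poincar\'e inequality}
By Kashin's theorem~\cite{Kas77}, for every even $N$ there is an orthogonal projection $P=P_N$ on $\R^N$, of rank $N/2$, such that $\|z\|_1\gtrsim\sqrt N\|z\|_2$ on both its range and its kernel. Applying this to $z-Pz$ gives
\begin{equation}\label{eq:K1}
\forall\,z\in\R^N,\qquad\|z\|_2\lesssim\|Pz\|_2+\frac{\|z\|_1}{\sqrt N}.
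\end{equation}
The same holds with $I-P$ in place of $P$. By Cauchy--Schwarz, there is therefore a universal $\sigma\in(0,\frac1{100})$ such that
\begin{equation}\label{eq:K2}
|\mathrm{supp}(z)|\le12\sigma N\implies\|z\|_2\lesssim\|z-Pz\|_2.
\end{equation}
Given $L\ge1$, let $X$ be a centered Gaussian vector with covariance $\Sigma=I+L^2P$. Let $\gamma_N$ be the law of its coordinatewise integer part $\lfloor X\rfloor\in\Z^N$.

\begin{lemma}\label{lem:poincare}
There is a universal constant $A\ge1$ with the following property. Let $(\Omega,\mu)$ be a countable probability space. Let $a:\Omega\to[0,1]^N$ satisfy $\mu\{a_i=0\}\ge\sigma$ for every $i$, and put $\omega_i(\xi)=N^{-1/2}+\1_{\{a_i(\xi)=0\}}$. If $\xi,\xi'\sim\mu$ and $x,x'\sim\gamma_N$ are independent, then every $f:\Omega\times\Z^N\to L_1$ with finite range satisfies
$$
\E\|f(\xi,x)-f(\xi',x')\|_1\le A\,\E\|f(\xi,x)-f(\xi',x)\|_1+AL\sum_{i=1}^N\sum_\pm\E\big[\omega_i(\xi)\|f(\xi,x\pm e_i)-f(\xi,x)\|_1\big].
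$$
\end{lemma}

The point is that $A$ does not depend on $L$.

\begin{proof}
By the cut decomposition of $L_1$ distances, we may assume that $f$ is $\{0,1\}$-valued. Put $F(\xi,X)=f(\xi,\lfloor X\rfloor)$ and $\bar F=\E_\xi F$. Let $(T_t)$ be the Ornstein--Uhlenbeck semigroup of $X$, and write $\|z\|_\Sigma^2=\langle\Sigma z,z\rangle$. We use the standard facts
\begin{equation}\label{eq:OU}
\Var(G)=2\int_0^\infty\E\|\nabla T_tG\|_\Sigma^2\ud t\qquad\text{and}\qquad\|\nabla T_tG\|_\Sigma\le\frac{e^{-t}\|G\|_\infty}{\sqrt{1-e^{-2t}}}.
\end{equation}
Fix $t$ and $X$. Write $v=v(\xi)=\nabla T_tF(\xi,X)$ and $\bar v=\E_\xi v$, and let $\1_\xi$ be the indicator of $\{i:a_i(\xi)=0\}$. By assumption, $\sigma\|\bar v\|_2^2\le\E_\xi\langle\bar v,\bar v\1_\xi\rangle$. Using~\eqref{eq:K1}, we get
$$
\sigma\|\bar v\|_2\le\E_\xi\|\bar v\1_\xi\|_2\le\E_\xi\|v-\bar v\|_2+\E_\xi\|v\1_\xi\|_1\lesssim\E_\xi\|P(v-\bar v)\|_2+\E_\xi\sum_i\omega_i|v_i|.
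$$
Since $L\|Pz\|_2\le\|z\|_\Sigma\le2L\|z\|_2$, it follows that $\|\bar v\|_\Sigma\lesssim\E_\xi\|v-\bar v\|_\Sigma+L\,\E_\xi\sum_i\omega_i|v_i|$. Multiplying by $\|\bar v\|_\Sigma$ and using~\eqref{eq:OU} gives
\begin{equation}\label{eq:pointwise}
\|\bar v\|_\Sigma^2\lesssim\E_\xi\|v-\bar v\|_\Sigma^2+\frac{Le^{-t}}{\sqrt{1-e^{-2t}}}\,\E_\xi\sum_i\omega_i|v_i|.
\end{equation}

Next, $T_t$ is an $L_1$ contraction, so
$$
\E_X|v_i|\le\liminf_{h\to0^+}\frac1h\E_X|F(\xi,X+he_i)-F(\xi,X)|\lesssim\sum_\pm\E_x|f(\xi,x\pm e_i)-f(\xi,x)|.
$$
For the last step, condition on the other coordinates of $X$. Then $X_i$ is Gaussian with variance at least $1$, so its density at an integer $k$ is at most a constant times its mass in $[k-1,k+1]$.

Now integrate~\eqref{eq:pointwise} over $X$ and $t$. By~\eqref{eq:OU}, the left side gives $\frac12\Var(\bar F)$, and the first term on the right gives at most $\frac12\E_x\Var_\xi(f)$. Since $\Var(f)=\E_x\Var_\xi(f)+\Var(\bar F)$, and the variance of a Boolean variable is half the probability that two independent copies differ, the lemma follows.
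\end{proof}

\subsection{A tower of weighted fibers}
Let $\Lambda$ be a large even integer, eventually a universal constant, and let $J$ be large in terms of $\Lambda$. Implicit constants below do not depend on $\Lambda$ unless this is indicated. Put
$$
L=\Lambda^4,\qquad\kappa=\Lambda^{-2},\qquad N_k=\Lambda^{J+k},\qquad N=N_J,\qquad(\Omega_k,\mu_k)=\prod_{j=1}^k(\Z^{N_j},\gamma_{N_j}).
$$
Note that $\sqrt N\le N_k\le N$. Let $M_0=\Omega_0$ be a single point, with $d_0=0$.

\begin{lemma}\label{lem:tower}
For $k=1,\ldots,J$ there are weights $a^k:\Omega_{k-1}\to[0,1]^{N_k}$, finite sets $M_k\subseteq M_{k-1}\times\Z^{N_k}$, pseudometrics $d_k$ on $M_k$, and Hilbert-valued maps $\Phi_k$ on $M_k$ with the following properties. Here $p=(\xi,x)$ and $p'=(\xi',x')$ are points of $M_k$.
\begin{enumerate}
\item[(A)] $\mu_k(M_k)\ge1-3ke^{-N^{1/5}}$ and $\log|M_k|\le\sqrt\Lambda N_k$.
\item[(B)] If $k\ge2$, then $\mu_{k-1}\{a_i^k=0\}\ge\sigma$ for every $i$.
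\item[(C)] $\|\Phi_k(p)-\Phi_k(p')\|^2\lesssim d_k(p,p')\le\kappa d_{k-1}(\xi,\xi')+L\min\{1,C\|\Phi_k(p)-\Phi_k(p')\|^2\}$.
\item[(D)] If $x=x'$, then $d_k(p,p')=\kappa d_{k-1}(\xi,\xi')$. If $\xi=\xi'$ and $x'=x\pm e_i$, then $d_k(p,p')\le a_i^k(\xi)/N_k$.
\item[(E)] $\|x-x'\|_2\lesssim\sqrt{N_k}\min\{L,1+d_k(p,p')\}$.
\item[(F)] A ball of radius $\d\ge N^{-2}$ in $M_k$ contains at most $\exp(\sqrt\Lambda N_k\d^{1/10})$ classes.
\end{enumerate}
\end{lemma}

We will also use the following consequence of Gaussian concentration. For independent $x,x'\sim\gamma_{N_k}$,
\begin{equation}\label{eq:spread}
\P\big[\|x-x'\|_2\ge L\sqrt{N_k}/2\big]\ge1-e^{-cN_k}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tower} assuming Lemma~\ref{lem:tower}]
Pull back each $d_k$ and $\Phi_k$ to $M=M_J$, and set
$$
\rho=\sum_{k=1}^J\lambda_kd_k,\qquad\text{where }\lambda_k=(2\kappa)^{J-k}.
$$
Since $\kappa\lambda_k=\lambda_{k-1}/2$, summing (C) gives $\rho(p,p')\asymp_\Lambda\sum_k\lambda_k\|\Phi_k(p)-\Phi_k(p')\|^2$. Hence $\cc_2(M,\sqrt\rho)\lesssim_\Lambda1$. Property (C) also shows that $\rho\lesssim L$. By (D), two points of $M$ that differ only at level $k$ satisfy $\rho\le2\lambda_kd_k$.

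Let $f:M\to L_1$ be $1$-Lipschitz for $\rho^\theta$. Extend it to $\Omega_J$ by giving it one of its values everywhere outside $M$. Sample $z\sim\mu_J$, obtain $z'$ by resampling levels $1,\ldots,k$, and put $V_k=\E\|f(z)-f(z')\|_1$.

Let $e_{k,i}$ be the $i$th unit vector of level $k$. Since $\Sigma\ge I$, translating $X$ by a unit vector changes its law by a density of $L_2$ norm at most $\sqrt e$. So by (A) and Cauchy--Schwarz, each of $z$, $z'$ and $z\pm e_{k,i}$ lies outside $M$ with probability at most $N^{-10}$. If $z$ and $z\pm e_{k,i}$ both lie in $M$, then their $\rho$-distance is at most $2\lambda_k/N_k$, and it is zero when $a_i^k=0$. Apply Lemma~\ref{lem:poincare} with the levels above $k$ fixed, which (B) permits. For $k\ge2$ this gives
$$
V_k\le AV_{k-1}+O_\Lambda\big(\lambda_k^\theta N_k^{\frac12-\theta}+N^{-9}\big).
$$
Also $V_1\lesssim_\Lambda\lambda_1^\theta+N^{-9}\lesssim_\Lambda2^JN^{-\theta}$. Because $\theta\ge\frac12$,
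$$
\lambda_k^\theta N_k^{\frac12-\theta}=N^{\frac12-\theta}\big(2^\theta\Lambda^{-\theta-\frac12}\big)^{J-k}\le N^{\frac12-\theta}(2/\Lambda)^{J-k}.
$$
Take $\Lambda\ge4A$, so that $(2A)^J\le\sqrt N$. Iterating the recursion yields $V_J\lesssim_\Lambda N^{\frac12-\theta}$.

Let $\mu$ be $\mu_J$ conditioned on $M$. By (E) and~\eqref{eq:spread}, $\rho\ge d_J\ge1$ on at least half of the pairs, so $\iint\rho^\theta\ud\mu\ud\mu\ge\frac12$. Now fix $\Lambda$. By (A) we have $\log|M|\lesssim N=\Lambda^{2J}$, so for large $n$ we can choose $J$ with $|M|\le n$ and $N\asymp\log n$. For bounded $n$, two points suffice.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tower}]
We induct on $k$, and write $\bar d=\kappa d_{k-1}$. The main task is to construct $a=a^k$ satisfying (B), together with a set $Y\subseteq M_{k-1}$ such that $\mu_{k-1}(M_{k-1}\setminus Y)\le2e^{-N^{1/5}}$, condition~\eqref{eq:holder} holds on $(Y,\bar d)$, and
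\begin{equation}\label{eq:typical}
\forall\,\xi\in Y,\ \forall\,\eta\in[N^{-1/4},1],\qquad\E_i\1_{\{a_i(\xi)<1\}}\le6\sigma\quad\text{and}\quad\E_i\1_{\{0<a_i(\xi)<\eta\}}\le\eta.
\end{equation}
For $k=1$, take $Y=M_0$ and $a\equiv1$. In Steps 1 and 2 we assume that $k\ge2$.

\smallskip\noindent{\em Step 1: a H\"older map on the base.}
For $\xi\in M_{k-1}$, let $v(\xi)$ be its level-$(k-1)$ component divided by $\sqrt{N_{k-1}}$. By (E), $\|v(\xi)-v(\xi')\|_2^2\lesssim Ld_{k-1}(\xi,\xi')$ on a maximal $1$-separated subset of $M_{k-1}$. Minty's theorem~\cite{Min70} states that a $\frac12$-H\"older map from a subset of any metric space to a Hilbert space extends to the whole space with the same constant. Let $w$ be such an extension. By (E), $\|w-v\|_2\lesssim\sqrt L$ everywhere. Put $u=\Lambda^{-7/2}w$. For large $\Lambda$,
\begin{equation}\label{eq:u}
\|u(\xi)-u(\xi')\|_2^2\le\bar d(\xi,\xi').
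\end{equation}
By~\eqref{eq:spread}, $\|u(\xi)-u(\xi')\|_2\ge\sqrt\Lambda/4$ outside a set of pairs of measure $e^{-cN_{k-1}}$.

\smallskip\noindent{\em Step 2: the weights.}
Define a $1$-periodic Lipschitz function by
\begin{equation}\label{eq:phi}
\phi(t)=\min\big\{1,\max\{0,\sigma^{-1}\mathrm{dist}(t,\Z)-1\}\big\}.
\end{equation}
Take independent standard Gaussian vectors $g_i$ and uniform phases $\vartheta_i\in[0,1]$ for $i\le N_k$. Put $b_i(\xi)=\phi(\langle g_i,u(\xi)\rangle+\vartheta_i)$.

Each event $\{b_i(\xi)=0\}$ has probability $2\sigma$. Expanding $\1_{\{\phi=0\}}$ in a Fourier series shows that the covariance of the events for $\xi$ and $\xi'$ is at most $e^{-\|u(\xi)-u(\xi')\|_2^2}$. So the random variable $\mu_{k-1}\{\xi\in M_{k-1}:b_i(\xi)=0\}$ has mean at least $\frac32\sigma$ and variance at most $e^{-\Lambda/16}+e^{-cN_{k-1}}$. Call $i$ bad if this variable is less than $\sigma$. By Chebyshev's inequality this has probability at most $\sigma/10$. Hence, with probability at least $\frac9{10}$, at most $\sigma N_k$ indices are bad. Put $a_i=b_i$ on $M_{k-1}$ if $i$ is not bad, and $a_i=0$ in all other cases. Then (B) holds.

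Fix $\xi\in M_{k-1}$. We claim that with probability at least $1-e^{-N^{1/5}}$, the weights $b$ satisfy~\eqref{eq:typical} at $\xi$ with $5\sigma$ in place of $6\sigma$, and satisfy~\eqref{eq:holder} for all $\xi'\in M_{k-1}$.

The two averages in~\eqref{eq:typical} have means $4\sigma$ and $2\sigma\eta$. So the first assertion follows from Chernoff's bound, applied to dyadic $\eta$, with failure probability $e^{-cN^{1/4}}$.

For the second assertion, suppose that $\bar d(\xi,\xi')\le\d$, and put $\zeta_i=|b_i(\xi)-b_i(\xi')|$. By~\eqref{eq:u}, $\zeta_i\lesssim\min\{1,\sqrt\d|G_i|\}$ for independent standard Gaussians $G_i$. Thus $\E_i\zeta_i^2\lesssim\d$ except with probability $e^{-2N_k}$. Since $|M_{k-1}|\le e^{N_k}$, a union bound gives the first inequality of~\eqref{eq:holder} for all $\xi'$.

The second inequality of~\eqref{eq:holder} is trivial when $\bar d\ge1$. When $\bar d\le N^{-2}$, it follows from the first, because $\E_i\zeta_i^4\le N(\E_i\zeta_i^2)^2$. So let $\d\in[N^{-2},1]$ be dyadic. Since $\zeta_i^4/\d\lesssim\min\{G_i^2,\d G_i^4\}$, we have $\E\exp(c\zeta_i^4/\d)\le1+C\d$. Markov's inequality therefore gives, for a large constant $C'$,
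$$
\P\big[\E_i\zeta_i^4>C'\d^{11/10}\big]\le\exp\big(-2N_k\d^{1/10}\big).
$$
The weights depend only on the class of $\xi'$. By (F), the number of classes with $\bar d(\xi,\xi')\le\d$ is at most
\begin{equation}\label{eq:basecount}
\exp\big(\sqrt\Lambda N_{k-1}(\Lambda^2\d)^{1/10}\big)\le\exp\big(N_k\d^{1/10}\big).
\end{equation}
As $N_k\d^{1/10}\ge N^{3/10}$, a union bound over the classes and over $\d$ proves the claim.

Let $Y$ be the set of $\xi$ for which the claimed event holds. By Markov's inequality, some realization has at most $\sigma N_k$ bad indices and $\mu_{k-1}(M_{k-1}\setminus Y)\le2e^{-N^{1/5}}$. For this realization, $a$ and $Y$ have the required properties.

\smallskip\noindent{\em Step 3: the space.}
Put $M_k=Y\times Z$, where
$$
Z=\big\{x\in\Z^{N_k}:\ \|x-Px\|_2\le3\sqrt{N_k}\ \text{ and }\ \|x\|_2\le3L\sqrt{N_k}\big\}.
$$
Then $\gamma_{N_k}(Z)\ge1-e^{-cN_k}$ and $|Z|\le(CL)^{N_k}$, which gives (A). Form the graph of Lemma~\ref{lem:fiber} over $(Y,\bar d)$, and let $\Phi_k$ be the associated map. Put $c_0=6\sigma/C_0$, and increase to $L$ the length of every horizontal edge that is longer than $c_0$. Let $d_k\ge\mathsf d$ be the new path pseudometric. Then (C) and (D) follow from~\eqref{eq:trivial}, Lemma~\ref{lem:fiber}, and the path that consists of one horizontal and one vertical edge.

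Suppose that $d_k(p,p')\le c_0$. Then $\hh_\xi(x,x')\le6\sigma$, so by~\eqref{eq:typical} the vector $x-x'$ has at most $12\sigma N_k$ nonzero entries. By~\eqref{eq:K2} and the definition of $Z$, we get $\|x-x'\|_2\lesssim\sqrt{N_k}$. Any path of length $\ell<L$ splits into $O(1+\ell)$ pieces, each of which has length at most $c_0$ or is a single vertical edge. Together with $\|x-x'\|_2\le6L\sqrt{N_k}$, this proves (E).

It remains to prove (F). For $\d\ge1$ it follows from (A), so let $d_k(p,p')\le\d\le1$. The class of $p'$ is determined by the class of $\xi'$ and the restriction of $x'-x$ to $\{i:a_i(\xi')>0\}$. By~\eqref{eq:basecount}, there are at most $\exp(N_k\d^{1/10})$ choices for the former. Since $\hh_{\xi'}(x,x')\le C_0\d$, applying~\eqref{eq:typical} with $\eta=\d^{1/8}$ shows that the latter has at most $tN_k$ nonzero entries, where $t=\min\{1,2C_0\d^{1/8}\}$. Its norm is at most $6L\sqrt{N_k}$. The logarithm of the number of such integer vectors is $O(tN_k\log(2L/t))=O(N_k\d^{1/10}\log\Lambda)$. For large $\Lambda$ this gives (F).
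\end{proof}

\section{Proof of Theorem~\ref{thm:end}}

We now attach many weighted fibers, at different scales, to a single hypercube.

\subsection{The construction}
Let $J$ be large, and let $q$ be the least even integer with $q\ge4\log J$. Put
$$
R_j=J^{j+1}\quad(0\le j\le J),\qquad m=R_J^5,\qquad N=m^{3q}.
$$
Choose vectors $g_i^j\in\{\pm1\}^N$ for $1\le j\le J$ and $1\le i\le m$, with entries $g^j_{il}$, such that:
\begin{itemize}
\item for each $j$ and each set $S$ of between $1$ and $4$ indices $l$, we have $|\E_i\prod_{l\in S}g^j_{il}|\le R_J^{-2}$;
\item for each set $S$ of between $1$ and $q$ pairs $(j,i)$, we have $|\E_l\prod_{(j,i)\in S}g^j_{il}|\le m^{-q}$.
\end{itemize}
Independent random signs have both properties with high probability, by Hoeffding's inequality and a union bound. Expand the $p$th power and use the second property together with Khintchine's inequality. For even $p\le q$ and $y\in\R^{Jm}$ this gives
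\begin{equation}\label{eq:khin}
\Big(\E_l\Big|\sum_{j,i}y_i^jg_{il}^j\Big|^p\Big)^{1/p}\le2\sqrt p\,\|y\|_2.
\end{equation}
Let $|\xi-\xi'|$ denote the Hamming distance on $\{\pm1\}^N$. In the same way, the first property gives $\E_i\langle g_i^j,\xi-\xi'\rangle^4\lesssim|\xi-\xi'|^2$ whenever $|\xi-\xi'|\le R_J$.

With $\phi$ as in~\eqref{eq:phi}, put
$$
a_i^j(\xi)=\phi\big(\vartheta_j+\langle g_i^j,\xi\rangle/\sqrt{R_j}\big).
$$
The law of $\langle g_i^j,\xi\rangle$ for uniform $\xi$ does not depend on $i$. So, by averaging, we can choose $\vartheta_j$ with $\E_\xi[a_i^j(\xi)^4]\ge\frac12$ for all $i$. The weights $a^j$ satisfy~\eqref{eq:holder} for the metric $|\xi-\xi'|/R_j$. Let $d_j$ be $R_j$ times the associated pseudometric $\mathsf d$ on $\{\pm1\}^N\times\{0,1\}^m$. By~\eqref{eq:trivial} and Lemma~\ref{lem:fiber}, $d_j$ is within a constant factor of a squared Hilbertian distance. Moreover, $|\xi-\xi'|\le d_j\le|\xi-\xi'|+R_j$, and $d_j=|\xi-\xi'|$ if the fiber coordinates agree.

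Let $M$ consist of all $(\xi,x)$ with $\xi\in\{\pm1\}^N$ and $x=(x^1,\ldots,x^J)\in(\{0,1\}^m)^J$. Equip it with the metric
$$
\rho\big((\xi,x),(\xi',y)\big)=\max_{1\le j\le J}\Big\{d_j\big((\xi,x^j),(\xi',y^j)\big)+R_{j-1}\1_{\{x^j\ne y^j\}}\Big\}.
$$
Note that $\log\log|M|\asymp J(\log J)^2$.

This space is sketchable. Given $r>0$, let $j\ge0$ be the least index with $r<R_j$, or $j=J$ if there is none. Put $d_0=|\xi-\xi'|$. If $\rho\le r$, then $x^k=y^k$ for all $k>j$, and $d_j\le r$. If $x^k=y^k$ for all $k>j$, then $\rho\le d_j+2r$. Hence the kernel
$$
d_j+Dr\,\1_{\{(x^k)_{k>j}\ne(y^k)_{k>j}\}}
$$
is at most $r$ when $\rho\le r$, and at least $(D-2)r$ when $\rho>Dr$. It is within a universal factor of a squared Hilbertian distance. So a sketch for Hilbert space separates the two cases if $D$ is a large constant.

\subsection{A multiscale inequality for cuts}
From now on $(\xi,x)$ is uniform in $M$. For a function $F$ of $\xi$, put $\partial_lF=\frac12(F|_{\xi_l=1}-F|_{\xi_l=-1})$. Let $t_j=R_{j-1}/N$, and let $T_j$ be the noise operator in $\xi$ with correlation $e^{-t_j}$. Let $\xi^{(0)},\xi^{(1)},\ldots,\xi^{(J)}$ be the stationary noise process at times $0,t_1,\ldots,t_J$, independent of $x$. We have $T_j\partial_l=e^{t_j}\partial_lT_j$. Bessel's inequality for the biased product measure that defines $T_j$ gives the pointwise bound
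\begin{equation}\label{eq:reverse}
\E_l(T_j\partial_lF)^2\le\frac{T_j(F^2)}{N(1-e^{-2t_j})}\le\frac{T_j(F^2)}{R_{j-1}}.
\end{equation}
Let $\mathcal B$ be the set of $\xi$ with $\max_{j,i}|\langle g_i^j,\xi\rangle|>N/R_J$. By Hoeffding's inequality, $\P[\mathcal B]\le1/R_J$.

Given $f:M\to\{0,1\}$, let $f_j$ be its average over $x^1,\ldots,x^{j-1}$. Put $\Delta_j=f_j-f_{j+1}$ and $V_j=\E\Delta_j^2$. Obtain $\tilde x$ from $x$ by resampling those $x_i^j$ for which $a_i^j(\xi)=0$, and put
$$
\eta_j=\E|f(\xi^{(0)},x)-f(\xi^{(j)},x)|+\E|f(\xi,x)-f(\xi,\tilde x)|.
$$

\begin{lemma}\label{lem:multi}
Every $f:M\to\{0,1\}$ satisfies
$$
\sum_{j=1}^J\frac{V_j}{\sqrt{R_j}}\lesssim\sqrt{Jq^3}\;\E\,\E_l|\partial_lf|+\sum_{j=1}^J\Big(\frac{\eta_j}{\sqrt{R_j}}+\E\big[\1_{\mathcal B}T_j(\Delta_j^2)\big]\Big).
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:end} assuming Lemma~\ref{lem:multi}]
Suppose that $F:M\to L_1$ satisfies $\sqrt\rho\le\|F(\cdot)-F(\cdot)\|_1\le\beta\sqrt\rho$. Write its distances as an integral $\int|f(\cdot)-f(\cdot)|$ over cuts $f$, and integrate Lemma~\ref{lem:multi}.

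Resampling $x^j$ changes a cut $f$ with probability at most $2\sum_{k\le j}V_k$, by the Walsh expansion in $x$. By Lemma~\ref{lem:fiber} and the choice of $\vartheta_j$, it moves the point by an expected $\sqrt\rho$-distance $\gtrsim\sqrt{R_j}$. Since the $R_j$ grow geometrically,
$$
J\lesssim\sum_j\frac1{\sqrt{R_j}}\sum_{k\le j}\int V_k\lesssim\sum_k\frac1{\sqrt{R_k}}\int V_k.
$$
On the other side, $\int\E|\partial_lf|\le\beta$. Both kinds of pairs in the definition of $\eta_j$ have expected $\rho$-distance at most $R_{j-1}$, so $\int\eta_j\le2\beta\sqrt{R_{j-1}}$. Each fiber $\{\xi\}\times(\{0,1\}^m)^J$ has diameter at most $2R_J$, so $\int\E_x\Delta_j^2\le\beta\sqrt{2R_J}$ for every $\xi$. Altogether,
$$
J\lesssim\beta\sqrt{Jq^3}+\beta\sqrt J+\beta J/\sqrt{R_J}.
$$
Thus $\beta^2\gtrsim J/(\log J)^3$. Taking the largest $J$ with $|M|\le n$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:multi}]
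We pair $\partial_lf$ with a bounded test function that has one term for each level.

\smallskip\noindent{\em Step 1: the test function.}
Fix $j$, and drop it from the notation where possible. Put $u=T_j\Delta_j$, so that $|u|\le1$ and $\E u^2\le V$. Let $\d_1,\ldots,\d_m$ be the martingale differences of $u$ obtained by revealing $x_1^j,\ldots,x_m^j$ in order. Put $S^2=\sum_i\d_i^2$. Burkholder's inequality~\cite{Bur88} gives $\E S^q\le q^q\E|u|^q\le q^qV$.

Fix a smooth $1$-periodic function $\Psi$ with $\Psi'=-1$ wherever $\phi>0$. Let $\Psi_i$ and $\Psi_i'$ be the values of $\Psi$ and $\Psi'$ at $\vartheta_j+\langle g_i^j,\xi\rangle/\sqrt{R_j}$. Define vectors in $\R^m$ by
$$
y=(\Psi_i\d_i)_{i=1}^m,\qquad\tilde y=y\1_{\{S\le eq\}},\qquad y^j=\tilde y-\E_{x^j}\tilde y.
$$
Then $\|y^j\|_2\lesssim q$ pointwise, and $\E\|y^j\|_2^2\lesssim V$. Evaluate $y^j$ at $(\xi^{(j)},x)$, and put
$$
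w_l^j=\sum_iy_i^jg_{il}^j,\qquad W_l^j=\sum_{k\ge j}w_l^k,\qquad W_l^{J+1}=0.
$$
By~\eqref{eq:khin}, there is $H\asymp\sqrt{Jq^3}$ such that $\E_l|W_l^j|^q\le(H/e)^q$ pointwise. So the set $\mathcal L$ of those $l$ with $\max\{|W_l^j|,|W_l^{j+1}|\}>H$ always has density at most $2e^{-q}\le2J^{-4}$.

Choose a smooth $\psi$ with $\psi(t)=t$ on $[-H,H]$, $|\psi|\le2H$, $0\le\psi'\le1$ and $|\psi''|\le2$. The variables $W_l^j$ and $W_l^{j+1}$ are functions of $(\xi^{(k)},x^k)_{k\ge j}$. Given these, the conditional expectation of $\partial_lf(\xi^{(0)},x)$ is $U_l^j=T_j\partial_lf_j(\xi^{(j)},x)$. Therefore
\begin{equation}\label{eq:telescope}
2H\,\E\,\E_l|\partial_lf|\ge\E\,\E_l\big[\partial_lf(\xi^{(0)},x)\psi(W_l^1)\big]=\sum_{j=1}^J\E\,\E_l\big[U_l^j\big(\psi(W_l^j)-\psi(W_l^{j+1})\big)\big].
\end{equation}

\smallskip\noindent{\em Step 2: removing the truncations.}
Call a quantity negligible if it is $O(V/\sqrt{JR_j})$, that is, $O(J^{-1}V/\sqrt{R_{j-1}})$. We have
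$$
\psi(W_l^j)-\psi(W_l^{j+1})=\psi'(W_l^{j+1})w_l^j+O\big((w_l^j)^2\1_{\{l\in\mathcal L\}}\big).
$$
Use H\"older's inequality in $l$ with exponents $2,4,4$, followed by~\eqref{eq:khin} and~\eqref{eq:reverse}. The remainder contributes $O(J^{-1}\E\|y^j\|_2^2/\sqrt{R_{j-1}})$ to~\eqref{eq:telescope}, which is negligible.

In the main term, $w_l^j$ has mean zero in $x^j$, while $W_l^{j+1}$ and $f_{j+1}$ do not depend on $x^j$. So we may replace $U_l^j$ by $v_l=T_j\partial_l\Delta_j$. By~\eqref{eq:reverse}, $\E\,\E_lv_l^2\le V/R_{j-1}$. The same H\"older inequality, followed by Cauchy--Schwarz, now shows that replacing $\psi'(W_l^{j+1})$ by $1$ causes a negligible error.

What remains is $\E\langle z,y^j\rangle$, where $z_i=\E_l[g_{il}^jv_l]$. It equals $\E\langle z,\tilde y\rangle$ because $z$ has mean zero in $x^j$. By~\eqref{eq:reverse} and the dual form of~\eqref{eq:khin} for $p=2$, we have $\|z\|_2\lesssim R_{j-1}^{-1/2}$ pointwise. Also
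$$
\E\|y-\tilde y\|_2\lesssim\E\big[S\1_{\{S>eq\}}\big]\le(eq)^{1-q}q^qV\lesssim V/J.
$$
So replacing $\tilde y$ by $y$ causes a negligible error. Since martingale differences are orthogonal, the $j$th term of~\eqref{eq:telescope} equals, up to negligible errors,
\begin{equation}\label{eq:main}
\E\langle z,y\rangle=e^{t_j}\sum_i\E_l\Big[g_{il}^j\,\E\big[(\partial_l\d_i)\,\d_i\Psi_i\big]\Big].
\end{equation}

\smallskip\noindent{\em Step 3: integration by parts.}
Writing $\d_i$ and $\Psi_i$ as affine functions of $\xi_l$, one checks that
$$
\E\big[(\partial_l\d_i)\,\d_i\Psi_i\big]=-\tfrac12\E\big[\d_i^2\partial_l\Psi_i\big]+\tfrac12\E\big[\xi_l\d_i^2\Psi_i\big]+\E\big[(\partial_l\d_i)^2\partial_l\Psi_i\big].
$$
Moreover, $g_{il}^j\partial_l\Psi_i=\Psi_i'/\sqrt{R_j}+O(1/R_j)$. By~\eqref{eq:reverse}, the third term contributes to~\eqref{eq:main} at most $O(R_j^{-1/2}\E\,\E_l(\partial_lu)^2)$, which is negligible. Up to the factor $e^{t_j}\in[1,2]$, the second term contributes
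$$
\frac1{2N}\sum_i\E\big[\langle g_i^j,\xi\rangle\d_i^2\Psi_i\big]=O\Big(\frac V{R_J}+\E\big[\1_{\mathcal B}T_j(\Delta_j^2)\big]\Big).
$$
Up to the same factor and a negligible error, the first term contributes
$$
-\frac1{2\sqrt{R_j}}\sum_i\E\big[\d_i^2\Psi_i'\big]\ge\frac1{2\sqrt{R_j}}\Big(\E u^2-C\sum_i\E\big[\d_i^2\1_{\{a_i^j=0\}}\big]\Big).
$$
By Jensen's inequality, $\E(u-\Delta_j)^2\le\eta_j$, so $\E u^2\ge V/2-\eta_j$. If the $\d_i$ were the martingale differences of $\Delta_j$, then the last sum would be at most the expected Walsh weight of $f(\xi,\cdot)$ on monomials containing a variable $x_i^j$ with $a_i^j(\xi)=0$. This weight is at most $\eta_j$. Since $\E(u-\Delta_j)^2\le\eta_j$, the actual sum is at most $4\eta_j$.

For large $J$ the negligible errors are absorbed, and the $j$th term of~\eqref{eq:telescope} is at least
$$
\frac{V_j}{5\sqrt{R_j}}-O\Big(\frac{\eta_j}{\sqrt{R_j}}+\E\big[\1_{\mathcal B}T_j(\Delta_j^2)\big]\Big).
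$$
Summing over $j$ proves the lemma.
\end{proof}

\end{document}
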